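# The Cuntz splice changes the Leavitt path ring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Leavitt path rings $L_{\mathbb Z}(E)$ and $L_{\mathbb Z}(F)$ of two finite irreducible graphs are Morita equivalent if and only if the graphs are flow equivalent. In particular $L_{2,\mathbb Z}$ and $L_{2-,\mathbb Z}$ are not isomorphic rings, so the algebraic Kirchberg–Phillips problem has a negative answer over $\mathbb Z$. No compatibility with the involution, the grading or the diagonal is assumed. We also show that $L_2\otimes L_2$ does not embed in $L_2$ over any field.

## 1. Introduction

Call a finite directed graph *irreducible* if it is strongly connected, has an edge, and is not a single cycle. If $E$ has adjacency matrix $N_E$, put
$$BF(E)=\operatorname{coker}(I-N_E^t),\qquad d(E)=\det(I-N_E).$$
Franks [Fr] proved that these two invariants classify irreducible graphs up to flow equivalence. The group determines $d(E)$ up to sign. Rørdam [Rø] proved that the sign does not affect the stable isomorphism class of the Cuntz–Krieger algebra.

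The *algebraic Kirchberg–Phillips problem* [AALP, ALPS, CH] asks whether Leavitt path algebras also forget the sign. Its test case compares $L_2$ with its Cuntz splice $L_{2-}$, given by the matrices
$$(2)\qquad\text{and}\qquad\begin{pmatrix}2&1&0\\1&1&1\\0&1&1\end{pmatrix}.$$
Both have $BF=0$, while $d$ is $-1$ and $+1$ respectively. The problem was posed over fields. It was taken up over commutative rings, especially $\mathbb Z$, in [JS, Ca].

**Previous results.**

- Flow equivalence implies Morita equivalence (Abrams, Louly, Pardo and Smith [ALPS]).
- The sign is invisible up to polynomial homotopy (Cortiñas and Montero; see [CH, §5]).
- There is no $*$-isomorphism $L_{2,\mathbb Z}\cong L_{2-,\mathbb Z}$ (Johansen and Sørensen [JS]). Carlsen [Ca] showed that $*$-isomorphism over $\mathbb Z$ is equivalent to isomorphism of graph groupoids, and asked about arbitrary isomorphisms.
- There is no graded unital homomorphism between $L_2$ and $L_{2-}$ (Arnone and Cortiñas; see [CH, §5]).
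- Graded Morita equivalence is strong shift equivalence (Bilich and Dor-On [BD]).

Each of these obstructions requires extra structure to be preserved. To my knowledge the problem itself was not decided over any nonzero coefficient ring.

**Theorem A.** *For irreducible graphs $E$ and $F$ the following are equivalent.*

1. *The rings $L_{\mathbb Z}(E)$ and $L_{\mathbb Z}(F)$ are Morita equivalent.*
2. *$BF(E)\cong BF(F)$ and $d(E)=d(F)$.*
3. *$E$ and $F$ are flow equivalent.*

*The rings are isomorphic if and only if the graph groupoids are isomorphic. The same statements hold for $\Lambda$-linear equivalences over any commutative ring $\Lambda$ with a homomorphism to the $2$-adic integers $\mathbb Z_2$.*

In particular, **$L_{2,\mathbb Z}$ and $L_{2-,\mathbb Z}$ are neither isomorphic nor Morita equivalent.**

I do not decide the problem over a field. There I prove the following.

**Theorem B.** *Let $k$ be a field, and let $E,F$ be irreducible with $d(E)\neq0$. If $L_k(E)$ and $L_k(F)$ are $k$-linearly Morita equivalent, then there is a smooth proper dg category whose $K_0$ is free of finite rank and whose Euler form has determinant $d(E)/d(F)$.*

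So an isomorphism $L_2\cong L_{2-}$ over a field would refute the analogue, for smooth proper dg algebras, of the Cartan determinant conjecture (see [CD] for that conjecture).

The last section settles a companion problem, the algebraic analogue of Kirchberg's embedding theorem. Previously only $*$-embeddings over $\mathbb Z$ had been excluded [BS].

**Theorem C.** *Over any field, $L_2^{\otimes m}$ embeds in $L_2^{\otimes n}$ if and only if $m\le n$.*

**Method.** Smith [Sm] views a Leavitt path algebra as what remains of a path algebra when finite-dimensional graded modules are discarded, its elements being maps defined on tails. We drop the grading and apply this idea to two path algebras at once. Given $L(E)=L(F)$, we compute modulo finite-dimensional spaces and show that the paths of $E$ and the ghost paths of $F$ are two charts of a smooth proper category. Its Euler determinant is $d(E)/d(F)$. An equivalence over $\mathbb Z_2$ lets us lift this category to a ring spectrum in which the Hopf map is nonzero. There a symmetry of iterated traces forces the determinant to be $1$ modulo $4$.

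## 2. Conventions and standard facts

Modules are right modules unless stated otherwise. We write $\langle-\rangle$ for thick closure and $K$ for nonconnective K-theory. Localization sequences are understood up to idempotent completion. Both $K$ and Hochschild homology $HH$ take them to fibre sequences, and both are additive on triangles of functors.

Over a commutative ring $\Lambda$, the algebra $L=L_\Lambda(E)$ is the path algebra of the doubled graph modulo
$$e^*e'=\delta_{ee'}\,r(e),\qquad v=\sum_{s(e)=v}ee^*.$$
Let $A$ and $A^-$ be the spans of the paths and of the ghost paths, with arrow ideals $J$ and $J^-$. The following facts are standard; see [AAS] and [Sm, §5].

**(L1)** $L$ is spanned by the elements $pq^*$. For each $\ell\in L$ we have $\ell J^n\subset A$ and $(J^-)^n\ell\subset A^-$ when $n$ is large. Also $J^nL=L$. As a left $A$-module, $L$ is the increasing union of the projective modules $\bigoplus_{|q|=n}Aq^*$, so it is flat.

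**(L2)** $L$ is the universal localization of $A$ at the injections $\bigoplus_{s(e)=v}r(e)A\to vA$, whose cokernels $S_v$ are the vertex modules. By flatness, $\langle S_v\rangle\to\operatorname{Perf}A\to\operatorname{Perf}L$ is a localization sequence. The same holds for the left vertex modules $S_v^-$ of $A^-$. Dually, it holds for the right $A^-$-modules
$$V_v=\operatorname{cone}\Big(vA^-\xrightarrow{(e^*)}\bigoplus_{s(e)=v}r(e)A^-\Big).$$

**(L3)** The bimodule $A$ has the projective resolution
$$P_A=\Big[\bigoplus_e As(e)\otimes r(e)A\to\bigoplus_v Av\otimes vA\Big],$$
and $A^-$ has a similar one. As an $A$–$A^-$-bimodule, $L$ is the cokernel of the injective endomorphism of $\bigoplus_vAv\otimes vA^-$ given by $v\otimes v\mapsto v\otimes v-\sum_{s(e)=v}e\otimes e^*$.

**(L4)** Over a field, $A$ is hereditary and $K_0(A)=\mathbb Z^{E^0}$. If $E$ is irreducible, then $L$ is purely infinite simple and has zero socle. The group $K_0(L)=BF(E)$ is then generated as a monoid by the vertices, and nonzero finitely generated projective modules with the same class are isomorphic.

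**(L5)** Subdividing an edge that ends at $v$ does not change $d(E)$. The old algebra is a full corner of the new one, and the class of the unit increases by $[v]$. By (L4), repeated subdivision makes the unit class any prescribed element of $BF(E)$. Hence, over a field, any Morita equivalence becomes an isomorphism after subdividing $E$.

## 3. Two presentations of one algebra

In this section $k$ is a field, $E$ and $F$ are irreducible, and $L=L_k(E)=L_k(F)$. Write $A,A^-$ for the subalgebras coming from $E$, and $B,B^-$ for those coming from $F$. Every statement also holds with $E$ and $F$ exchanged.

**Lemma 3.1.** *$A\cap B^-$ is finite-dimensional.*

*Proof.* Fix a cycle $c$ of $F$. Let $T$ be the $L$-module whose basis consists of the infinite paths $\xi$ tail-equivalent to $c^\infty$, with $\xi f^*=f\xi$ whenever this path exists. It is simple [Ch] and finitely presented [AMT]. Since $L$ has zero socle, $T$ has no nonzero projective submodule.

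Write $T=L/\sum z_iL$ with finitely many $z_i$. Choose $n$ with $\mathfrak r=\sum z_iJ_A^n\subset A$, and put $T_0=A/\mathfrak r$. Then $T=T_0\otimes_AL$.

We show that $T_0$ is finite-dimensional by an argument going back to Lewin. Choose $m\ge1$ such that $\mathfrak r$ is generated by $\mathfrak r\cap A_{\le m}$. Let $T'\subset T''$ be the images of $A_{<m}\subset A_{\le m}$ in $T_0$. Choose a decomposition $T''=T'\oplus Q$ over the vertex algebra $A_0$. The edges map $T'$ into $T''$, so
$$Z=T'\oplus(Q\otimes_{A_0}A)$$
is an $A$-module. The map $A\to Z$, $1\mapsto\bar1$, kills $\mathfrak r\cap A_{\le m}$. It therefore induces an inverse to the evident map $Z\to T_0$. By flatness, the projective module $Q\otimes_{A_0}L$ embeds in $T$. Hence $Q=0$ and $T_0=T'$.

By (L1), each $t\in T$ satisfies $tJ_A^N\subset T_0\otimes1$ for some $N$. So $tA$ is finite-dimensional.

For each vertex $w$ of $F$, choose a basis path $\xi_w$ that starts at $w$ and uses an edge outside $c$. It is not periodic, so the paths $q\xi_w$ with $r(q)=w$ are distinct. Thus $b\mapsto(\xi_wb)_w$ is injective on $B^-$. It maps $A\cap B^-$ into the finite-dimensional space $\bigoplus_w\xi_wA$. ∎

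As in the theory of ends of groups, call a subspace $M\subset L$ *almost invariant* if $(M+\ell M)/M$ is finite-dimensional for all $\ell\in L$. By (L1), the subspaces $A$, $B$ and the powers of their arrow ideals are almost invariant.

**Lemma 3.2.** *If $M$ is almost invariant and $M\cap A^-$ is finite-dimensional, then the left $A$-module $AM$ is finitely generated.*

*Proof.* There are a finite-dimensional space $U$ and maps $\partial_e:M\to M$ with $e^*y-\partial_ey\in U$ for all $y\in M$. Since $\sum ee^*=1$, the element $y-\sum_e e\,\partial_ey$ lies in the finite-dimensional space $U'=AM\cap\sum_eeU$.

For $p=e_1\cdots e_m$ put $\partial_p=\partial_{e_m}\cdots\partial_{e_1}$. Induction gives
$$y\in\sum_{|p|=m}p\,\partial_py+AU',\qquad \partial_py\in p^*y+A^-U.$$
When $m$ is large, $p^*y\in A^-$, so $\partial_py$ lies in $W=M\cap(A^-+A^-U)$. By (L1), $A^-$ has finite codimension in $A^-+A^-U$, so $W$ is finite-dimensional. Thus $AM=A(W+U')$. ∎

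**Lemma 3.3.** *There is an $A$–$B$-subbimodule $I$ of $L$, contained in $B$, that is finitely generated and projective on each side and satisfies $I\otimes_BL\cong L$.*

*Proof.* By Lemmas 3.1 and 3.2, $BA$ is a finitely generated left $B$-module. So (L1) gives $I:=AJ_B^m\subset B$ for large $m$. This right ideal contains $J_B^m$, so it is finitely generated and projective, and $I\otimes_BL=IL=L$.

Lemma 3.2 applied to $M=J_B^m$ shows that $I$ is finitely generated on the left. By (L1) it lies in a projective left $A$-module, so it is projective. ∎

**Proposition 3.4.** *Put $n=|E^0|+|F^0|$.*

1. *$L$ is perfect as an $A$–$B^-$-bimodule.*
2. *The fibre of $HH(A)\oplus HH(B^-)\to HH(L)$ is $k^n$, concentrated in degree $0$.*

*Proof.* For (1), apply $I\otimes_B-$ to the $B$–$B^-$-resolution of $L$ in (L3).

For (2), let $I'\subset A$ be the $B$–$A$-bimodule given by Lemma 3.3 with the graphs exchanged. By flatness, $I\otimes_BI'$ is the ideal $\mathfrak a=II'$ of $A$. We have $\mathfrak aL=L$. Writing $1=\sum a_i\ell_i$ with $a_i\in\mathfrak a$ and using (L1), we see that $\mathfrak a$ contains a power of $J_A$.

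So the bimodule $A/\mathfrak a$ is a finite extension of one-dimensional vertex bimodules. Derived tensor product with each of these factors through $\operatorname{Perf}k$. By additivity, $-\otimes_A\mathfrak a$ induces the identity on $HH_*(A)/k^{E^0}$, where $k^{E^0}$ is the span of the vertex classes. By symmetry, $-\otimes_AI$ induces an isomorphism
$$HH_*(A)/k^{E^0}\cong HH_*(B)/k^{F^0}.\tag{1}$$
This functor commutes with the localizations to $\operatorname{Perf}L$.

Now grade everything by the length grading of $F$. By (L2), the fibre of $HH(B)\to HH(L)$ is the Hochschild homology of
$$\operatorname{REnd}_B\Big(\bigoplus S_w\Big)=k^{F^0}\oplus k^{F^1}[-1],$$
where the second summand has weight $-1$. This fibre has weights $\le0$, and its weight zero part is $k^{F^0}$. The same holds for $B^-$ with the weights reversed. Therefore
$$Y:=\operatorname{cone}\big(HH(B^-)\to HH(L)\big)\simeq HH(B)_{>0}\oplus k^{F^0}[1].$$
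The map $HH(A)\to Y$ factors through $HH(B)$. By (1), its kernel on homology is $k^{E^0}$ in degree $0$, and its cokernel is $k^{F^0}$ in degree $1$. ∎

Let $\mathcal V$ be the abelian category of vector spaces modulo finite-dimensional ones. Its morphisms are linear maps modulo maps of finite rank. By (L1), in $\mathcal V$ the space $A$ is an $L$–$A$-bimodule and $B^-$ is a $B^-$–$L$-bimodule.

**Proposition 3.5.** *Let $H_0=B^-A\subset L$. Then*
$$H_0\cong A\oplus B^-\quad\text{as $B^-$–$A$-bimodules in }\mathcal V.\tag{2}$$
*Moreover $H_0$ is a perfect $B^-$–$A$-bimodule.*

*Proof.* Choose a finite-dimensional $U$ with $bA\subset A+U$ for each vertex and ghost edge $b$ of $F$. Then $A+B^-U$ is a left $B^-$-module, so it contains $H_0$. By (L1), $A+B^-$ has finite codimension in $H_0$. With Lemma 3.1 this gives (2).

The complex $P=P_{B^-}\otimes_{B^-}H_0\otimes_AP_A$ is a projective bimodule resolution of $H_0$. It is the total complex of a square whose terms are finite sums of modules $B^-w\otimes w'H_0v'\otimes vA$.

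Consider this square modulo maps that factor through finitely generated projective bimodules. There it depends only on $H_0$ as a bimodule in $\mathcal V$, so it splits according to (2). In the summand belonging to $A$, the differentials in the $P_A$ direction are sums of retracts of the differentials of $B^-w\otimes P_A$. The latter are split injective with finitely generated cokernel $B^-w\otimes A$, so they become invertible. In the summand belonging to $B^-$, the differentials in the other direction become invertible.

Thus $P$ is contractible modulo such maps. Its identity is therefore homotopic to a chain map with finitely generated image. That image lies in a bounded subcomplex of finitely generated projectives, so $P$ is perfect. ∎

## 4. Gluing the two charts

In §§4–6, tensor products and Homs are derived, and linear categories are stable ∞-categories. We allow the base to be a connective $E_\infty$-ring. Path algebras still make sense there, with modules the representations of the quiver. We then *define* $L(E)$ and $L(F)$ by the localizations (L2) of $A$ and of $B^-$. These constructions commute with base change.

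Put $\Gamma=B^-\otimes A^{\rm op}$, so that $B^-$–$A$-bimodules are left $\Gamma$-modules. Let $\mathcal T=\langle S_w^-\otimes S_v\rangle$. Call a bimodule *torsion* if it lies in the localizing subcategory generated by $\mathcal T$.

Suppose $L=L(E)=L(F)$. A *model* is a perfect bimodule $H$, a map $H\to L$ with torsion cone, and a lift of $1\in L$ to $H$. For a model we have $L\otimes_{B^-}H\simeq L\simeq H\otimes_AL$.

Over a field, $H_0$ is a model, because (L1) shows that $L/H_0$ is a union of finite-dimensional nilpotent bimodules. Any model $H$ exhibits $L$ as a filtered colimit of models $H_i$ with $\operatorname{cone}(H\to H_i)\in\mathcal T$. By compactness, any two models map to a common one, with cones in $\mathcal T$.

We glue by a lax pullback, as in [LT]. Let $\mathcal P$ be the category of triples
$$X=(X_+,\,X_-,\,g:X_+\to X_-\otimes_{B^-}H),\qquad X_+\in\operatorname{Perf}A,\quad X_-\in\operatorname{Perf}B^-.$$
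Its morphisms are
$$\operatorname{Hom}(X,Y)=\operatorname{fib}\big(\operatorname{Hom}(X_+,Y_+)\oplus\operatorname{Hom}(X_-,Y_-)\to\operatorname{Hom}_A(X_+,Y_-\otimes H)\big).\tag{3}$$
It has a semiorthogonal decomposition with pieces $\operatorname{Perf}A$ and $\operatorname{Perf}B^-$. Its ind-completion consists of all such triples of modules. Write $i_+Y=(Y,0)$ and $i_-Y=(0,Y)$, and put
$$\mathcal O=(A,B^-,1),\qquad \mathcal C=\langle\mathcal O,\ i_+S_v,\ i_-V_w\rangle\subset\mathcal P.$$

**Lemma 4.1.** *The functor $\pi X=\operatorname{cone}(X_+\otimes_AL\to X_-\otimes_{B^-}L)$ gives a localization sequence $\mathcal C\to\mathcal P\to\operatorname{Perf}L$.*

*Proof.* We compute the right orthogonal of $\mathcal C$ in $\operatorname{Ind}\mathcal P$ using (3). A triple $Y$ is orthogonal to all $i_-V_w$ exactly when $Y_-$ is an $L$-module. In that case $Y_-\otimes H=Y_-$ and $\operatorname{Hom}(\mathcal O,Y)=Y_+$. If also $Y_+=0$, then $Y$ is orthogonal to all $i_+S_v$. So the orthogonal is $i_-D(L)$, and by (3) the left adjoint of its inclusion is $\pi$. ∎

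**Proposition 4.2.** *Over a field, for any model $H$, the category $\mathcal C$ is smooth and proper, and $HH(\mathcal C)=k^n$ in degree $0$. If $d(E)\ne0$, then*
$$K_0(\mathcal C)=\ker\big(K_0(\mathcal P)\to K_0(L)\big)\cong\mathbb Z^n,$$
*and the Euler form has determinant $d(E)/d(F)$.*

*Proof.* *Properness.* By (3) and (L2), the Homs between generators are finite-dimensional, except possibly for shifts of these four complexes:
$$\operatorname{cone}(A\oplus B^-\to H),\qquad \operatorname{Hom}_A\big(S_v,\operatorname{cone}(A\to H)\big),$$
$$V_w\otimes_{B^-}\operatorname{cone}(B^-\to H),\qquad \operatorname{Hom}_A(S_v,V_w\otimes_{B^-}H).$$
Changing the model alters these by finite-dimensional complexes, so we may take $H=H_0$. In $\mathcal V$, the functor $\operatorname{Hom}_A(S_v,-)$ kills right $L$-modules, such as $B^-$. The functor $V_w\otimes_{B^-}-$ kills left $L$-modules, such as $A$. By (2), all four complexes are acyclic in $\mathcal V$.

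*Smoothness.* The functors $fX=\operatorname{fib}(g)$ and $X\mapsto X_-$ are corepresented by the compact objects $i_+A$ and $i_-B^-$. The identity of $\operatorname{Ind}\mathcal P$ is an iterated extension of the functors
$$i_+fX,\qquad i_+(X_-\otimes H),\qquad i_-X_-.$$
The localization functor of Lemma 4.1 is $i_-(fX\otimes_AL)[1]$.

These four functors are induced from the bimodules $A$, $H$, $B^-$ and ${}_AL_{B^-}$. All four bimodules are perfect, the last by Proposition 3.4(1). So the fibre of the map from the identity to the localization is a perfect $\mathcal P$-bimodule. This fibre is induced from the diagonal bimodule of $\mathcal C$. Induction is fully faithful and preserves colimits, so that diagonal is perfect.

*Invariants.* Lemma 4.1 and Proposition 3.4(2) give $HH(\mathcal C)$.

Suppose $d(E)\ne0$, and put $D=|K_0(L)|=|d(E)|=|d(F)|$. The classes of the $S_v$ generate $K_0\langle S_v\rangle$ and are independent in $K_0(A)$. So $K_1(A)\to K_1(L)$ is onto, and Lemma 4.1 gives the stated $K_0(\mathcal C)$.

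The classes of the $i_+S_v$ and the $i_-V_w$ span the kernels of the two surjections $\mathbb Z^{E^0}\to K_0(L)$ and $\mathbb Z^{F^0}\to K_0(L)$. Together they therefore span a sublattice of index $D$ in $K_0(\mathcal C)$. Since $\operatorname{Hom}(i_-V_w,i_+S_v)=0$, their Gram matrix is block triangular, with diagonal blocks $I-N_E$ and $I-N_F^t$. The Euler form thus has determinant $d(E)d(F)/D^2=d(E)/d(F)$. ∎

Together with (L5), this proves **Theorem B**.

## 5. A congruence for Euler forms

Let $\mathbb S$ be the sphere spectrum and $\eta\in\pi_1\mathbb S$ the Hopf map.

**Lemma 5.1.** *There is an $E_\infty$-ring $R$ whose only nonzero homotopy groups are $\pi_0R=\mathbb Z/4$ and $\pi_1R=\mathbb Z/2$, the latter generated by $\eta$.*

*Proof.* Write $\mathbb L$ for $E_\infty$ cotangent complexes. The map $\tau_{\le1}\mathbb S\to\mathbb Z$ is the square-zero extension given by a derivation $\mathbb L_{\mathbb Z}\to\mathbb F_2[2]$ [HA, §7.4.1]. It suffices to extend this derivation to $\mathbb Z/4$. The obstruction is pulled back from the obstruction for $\mathbb F_2$ along
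$$\mathbb F_2\otimes_{\mathbb Z/4}\mathbb L_{(\mathbb Z/4)/\mathbb Z}\to\mathbb L_{\mathbb F_2/\mathbb Z}.$$
This is the map on cotangent fibres induced by the map of augmented $\mathbb F_2$-algebras $\mathbb F_2\otimes_{\mathbb Z}\mathbb Z/4\to\mathbb F_2\otimes_{\mathbb Z}\mathbb F_2$. The source is the free simplicial commutative algebra on a class of degree one, and the map is zero on $\pi_1$. So the algebra map factors through $\mathbb F_2$, and the displayed map is null. ∎

The module $R$ has a finite filtration with quotients $\mathbb F_2,\mathbb F_2,\mathbb F_2[1]$. Hence $-\otimes_R\mathbb F_2$ detects zero objects and compact objects in $R$-linear categories. In particular it detects smoothness and properness. We compute Euler characteristics after reduction to $\mathbb F_2$.

The next result is an analogue of Stickelberger's congruence for discriminants.

**Theorem 5.2.** *Let $C$ be a smooth proper $R$-linear category with $HH(C/R)\otimes_R\mathbb F_2\simeq\mathbb F_2^n$. Let $P_1,\dots,P_n\in C$ be such that $G=(\chi(P_i,P_j))$ has odd determinant. Then $\det G\equiv1\pmod4$.*

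The two ways of iterating a trace agree [BN, CP]. We need to keep track of a path between them, so we first construct one.

### Dimensions

A symmetric monoidal ∞-category is *rigid* if all its objects are dualizable. Let $\mathfrak B$ be the free rigid one on an object $x$; it exists by the adjoint functor theorem [HSS, §2.1]. Put $c=\dim x\in\operatorname{End}(1)$.

An object $X$ of a rigid category is classified by a symmetric monoidal functor from $\mathfrak B$, and $\dim X$ is the image of $c$. Fix a path $\rho:\dim x\simeq\dim x^\vee$. It gives paths $\rho_X:\dim X\simeq\dim X^\vee$, natural for equivalences and for symmetric monoidal functors.

On fundamental groups, the dimension map of $\operatorname{Perf}R$ gives
$$\varepsilon:GL_n(\mathbb Z/4)\to\pi_1R=\mathbb Z/2.$$
For $n\ge3$ this factors through the determinant, because $SL_n(\mathbb Z/4)$ is generated by commutators. On permutation matrices, the dimension map is the Barratt–Priddy–Quillen map $B\Sigma_n\to\Omega^\infty\mathbb S$ followed by the unit. It sends a transposition to $\eta$. Hence
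$$\varepsilon(g)=0\iff\det g=1.\tag{4}$$
By duality, the dimension map of $(\operatorname{Perf}R)^{\rm op}$ also satisfies (4).

### Iterated dimensions

Let $\mathcal S$ be the symmetric monoidal $(\infty,2)$-category of smooth proper $R$-linear categories. In it $\operatorname{End}(1)=\operatorname{Perf}R$, each object has dual $C^\vee\simeq C^{\rm op}$, and each 1-morphism $\varphi$ has a left adjoint and a right adjoint $\varphi^r$.

Let $\mathbb D$ be the symmetric monoidal double ∞-category of lax squares in $\mathcal S$ [JFS]. We regard it as a bisimplicial object in $E_\infty$-monoids. We use the following properties; see [JFS] and [HSS, §2].

- The horizontal category $\mathbb D_{\bullet,0}$ and the vertical category $\mathbb D_{0,\bullet}$ are both the underlying ∞-category of $\mathcal S$.
- Transposing $\mathbb D$ corresponds to reversing the 2-cells of $\mathcal S$.
- Every row and column is rigid. With a suitable orientation of squares, the dual of a vertical arrow $\varphi$ in $\mathbb D_{\bullet,1}$ is $(\varphi^r)^\vee$.
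- Taking dimensions in the rows gives a symmetric monoidal functor $\operatorname{Tr}:\mathbb D_{0,\bullet}\to\operatorname{Perf}R$, namely $HH(-/R)$. Taking dimensions in the columns gives one from $\mathbb D_{\bullet,0}$ to $(\operatorname{Perf}R)^{\rm op}$. Both send $C$ to $\dim C$.

Let $\Omega\simeq\Omega^\infty R$ be the space of squares all of whose sides are the identity of $1$. Let
$$u,u':(\operatorname{Perf}R)^{\simeq}\to\Omega$$
be the dimension maps of the two target categories above. Thus $u$ is the vertical dimension of a horizontal arrow. The map $u'$ is the horizontal dimension of a vertical arrow, that is, $\operatorname{Tr}$ applied to an endomorphism of $1$.

**Lemma 5.3.** *There is a path $\kappa(C):u(\dim C)\simeq u'(\dim C)$, natural in the pair $(\mathbb D,C)$, with these properties.*

1. *It is the canonical path $\dim(\operatorname{Tr}C)\simeq\operatorname{Tr}(\dim C)$ of the symmetric monoidal functor $\operatorname{Tr}$.*
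2. *Transposing $\mathbb D$ exchanges $u$ with $u'$ and reverses $\kappa(C)$.*

*Proof.* Regard $\mathfrak B$ as a simplicial $E_\infty$-monoid. Using the closed symmetric tensor product of $E_\infty$-monoids [GGN], put $(\mathfrak B\boxtimes\mathfrak B)_{p,q}=\mathfrak B_p\otimes\mathfrak B_q$. Apply the universal property of $\mathfrak B$ first to each row and then to the zeroth column:
$$\operatorname{Map}(\mathfrak B\boxtimes\mathfrak B,\mathbb D)\simeq\operatorname{Map}(\mathfrak B,\mathbb D_{0,\bullet})\simeq\mathbb D_{0,0}.$$
So there is a contractible space of maps $\beta$ with $\beta(x,x)=C$.

The symmetric monoidal functor $\beta(c,-)$ sends $x$ to $\dim C$. This gives a path $\beta(c,c)\simeq u(\dim C)$. Likewise $\beta(-,c)$ gives a path $\beta(c,c)\simeq u'(\dim C)$. Both paths lie in $\Omega$, because $\beta$ preserves units in each variable. Define $\kappa(C)$ to be the inverse of the first followed by the second. Transposition exchanges the two paths, which proves (2).

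For each simplex $y$ of $\mathfrak B$, the functor $\beta(-,y)$ classifies $\beta(x,y)$. Hence $\beta(c,-)\simeq\operatorname{Tr}\circ\,\beta(x,-)$ as symmetric monoidal functors. At $c$ this equivalence is the second path. This proves (1). ∎

### Proof of Theorem 5.2

Adding copies of $\operatorname{Perf}R$, we may assume $n\ge3$. Let $C_0=(\operatorname{Perf}R)^n$, and let $\iota:C_0\to C$ classify the $P_i$.

The endomorphism $\operatorname{Tr}(\iota^r\iota)$ of $R^n$ has entries $\dim\operatorname{Hom}(P_i,P_j)$, so it is $G$ modulo $4$. It is invertible, so $\operatorname{Tr}(\iota)$ is split injective. The complement vanishes after reduction to $\mathbb F_2$. Hence $\operatorname{Tr}(\iota)$ is an equivalence.

Given any equivalence $\theta:\dim C_0\simeq\dim C$, the four paths
$$\begin{array}{ccc}u(\dim C_0)&\xrightarrow{\ \kappa(C_0)\ }&u'(\dim C_0)\\ {\scriptstyle u(\theta)}\downarrow&&\downarrow{\scriptstyle u'(\theta)}\\ u(\dim C)&\xrightarrow{\ \kappa(C)\ }&u'(\dim C)\end{array}$$
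form a loop in $\Omega$. Let $s(C,C_0)\in\mathbb Z/2$ be its class. It is independent of $\theta$, because $u$ and $u'$ both satisfy (4). It therefore depends only on the equivalence classes of $C$ and $C_0$. We compute $s(C^\vee,C_0^\vee)$ in two ways.

*First computation.* Passing to opposite categories is a symmetric monoidal equivalence from $\mathcal S$ to $\mathcal S$ with its 2-cells reversed. It identifies $\mathbb D$ with its transpose. By Lemma 5.3(2), it carries the loop for $(C,C_0)$ to the reverse of a loop for $(C^{\rm op},C_0^{\rm op})$. One loop is null exactly when the other is. Since $C^{\rm op}\simeq C^\vee$,
$$s(C^\vee,C_0^\vee)=s(C,C_0).\tag{5}$$

*Second computation.* Let $\mu_C:(\operatorname{Tr}C)^\vee\simeq\operatorname{Tr}(C^\vee)$ be the equivalence given by monoidality. By Lemma 5.3(1) and the naturality of $\rho$ for $\operatorname{Tr}$,
$$\kappa(C^\vee)\circ u(\mu_C)\circ\rho_{\operatorname{Tr}C}\simeq u'(\rho_C)\circ\kappa(C).$$
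The same holds for $C_0$. Take $\theta=\operatorname{Tr}(\iota)$, and put
$$\theta'=\rho_C\,\theta\,\rho_{C_0}^{-1},\qquad\theta''=\mu_C\,(\theta^\vee)^{-1}\mu_{C_0}^{-1}.$$
These two homotopies, and the naturality of $\rho$ for $\theta$, show that the loop defining $s(C,C_0)$ is freely homotopic to the loop with sides
$$\kappa(C_0^\vee),\quad u'(\theta'),\quad\kappa(C^\vee),\quad u(\theta'').$$
Replacing $u(\theta'')$ by $u(\theta')$ gives a loop defining $s(C^\vee,C_0^\vee)$.

Monoidality gives $\theta''=\operatorname{Tr}(\iota^\vee)^{-1}$. Applying $\rho$ to the object $\iota$ of the row $\mathbb D_{\bullet,1}$ gives $\theta'=\operatorname{Tr}((\iota^r)^\vee)$. Therefore
$$s(C^\vee,C_0^\vee)-s(C,C_0)=\varepsilon(\theta''^{-1}\theta')=\varepsilon\big(\operatorname{Tr}((\iota^r\iota)^\vee)\big)=\varepsilon(G^t).$$
By (5) and (4), $\det G\equiv1\pmod4$. ∎

## 6. Proof of Theorem A

Conditions (2) and (3) are equivalent by [Fr]. Matsumoto and Matui [MM] proved that the graph groupoids are isomorphic exactly when $d(E)=d(F)$ and some isomorphism $BF(E)\cong BF(F)$ matches the unit classes. Isomorphic groupoids have isomorphic Leavitt path algebras over every commutative ring. With (L5), this gives (2)⇒(1).

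Conversely, reduction to $\mathbb F_2$ shows that a Morita equivalence induces $BF(E)\cong BF(F)$, and that an isomorphism also matches the unit classes. It remains to prove the following.

**Claim.** *If $M$ is an invertible $L_{\mathbb Z_2}(F)$–$L_{\mathbb Z_2}(E)$-bimodule over $\mathbb Z_2$, then $d(E)=d(F)$.*

We know that $d(E)=\pm d(F)$, so assume both are nonzero.

**Step 1: lifting the equivalence to $R$.** By (L5), we may assume that $M/2M$ is free of rank one on the right. Then so is $M/4M$. It therefore comes from an isomorphism $L_{\mathbb Z/4}(F)\cong L_{\mathbb Z/4}(E)$.

The algebra $L_R(E)$ is connective with $\pi_0=L_{\mathbb Z/4}(E)$. Finitely generated projective modules, and maps between them, lift from $\pi_0$. So the vertices and ghost edges of $F$ lift to a map of $R$-algebras $B^-_R\to L_R(E)$. It inverts the maps in (L2), because it does so on $\pi_0$. We obtain a map $L_R(F)\to L_R(E)$. It is an equivalence, since its reduction to $\mathbb F_2$ is one.

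Write $L_R$ for the common algebra. As a bimodule, it reduces to $M/4M$.

**Step 2: the obstruction to a model.** Let the base $\Lambda$ be $\mathbb Z_2$, $\mathbb Z/4$ or $R$, and let $N$ be an invertible $L(F)$–$L(E)$-bimodule. Consider the square of algebras
$$\begin{array}{ccc}B^-\otimes A^{\rm op}&\to&L(F)\otimes A^{\rm op}\\\downarrow&&\downarrow\\B^-\otimes L(E)^{\rm op}&\to&L(F)\otimes L(E)^{\rm op}.\end{array}\tag{6}$$
Tensoring a $\Gamma$-module $Y$ with this square gives a square with total fibre
$$\operatorname{fib}(B^-\to L(F))\otimes_{B^-}Y\otimes_A\operatorname{fib}(A\to L(E)).$$
This total fibre is torsion, and the three localizations of $Y$ are right orthogonal to $\mathcal T$. So if $Y$ is itself right orthogonal to $\mathcal T$, it is the pullback of its three localizations.

By (L3), $N$ is perfect over each of the three localized algebras. Hence $N$ is compact in the quotient of $D(\Gamma)$ by the torsion modules. By the Neeman–Thomason theorem [Ne, Th], $N$ is the image of a perfect $\Gamma$-module if and only if its boundary class
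$$\partial[N]\in K_{-1}(\mathcal T_\Lambda)$$
vanishes. This class is compatible with base change.

**Step 3: the obstruction vanishes.** The category $\mathcal T_{\mathbb Z_2}$ consists of the complexes whose total homology is finitely generated over $\mathbb Z_2$ and killed by powers of both arrow ideals. Indeed, such a homology module has a finite filtration by vertex bimodules tensored with finitely generated $\mathbb Z_2$-modules, and the latter are perfect.

So $\mathcal T_{\mathbb Z_2}$ has a bounded t-structure. Every small stable ∞-category with a bounded t-structure has $K_{-1}=0$ [AGH]. Thus $\partial[M]=0$, and hence $\partial[M/4M]=0$.

Tensoring the two localization sequences in (L2) identifies $K(\mathcal T_\Lambda)$ with the total fibre of $K$ applied to (6). For a connective algebra, the map from its K-theory to that of its $\pi_0$ has $2$-connective fibre (Waldhausen; see [LT, §2]). This applies to the base change $R\to\mathbb Z/4$ at each corner of (6). The total fibre of a square of $2$-connective spectra is connective. So
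$$K_{-1}(\mathcal T_R)\to K_{-1}(\mathcal T_{\mathbb Z/4})$$
is injective, and $\partial[L_R]=0$.

We obtain a perfect $H$ and a map $H\to L_R$ with torsion cone. The image of $1$ in that cone comes from an object of $\mathcal T_R$. Pulling back along this object enlarges $H$ to a model.

**Step 4: conclusion.** Form $\mathcal C_R$ as in §4. Its reduction to $\mathbb F_2$ is the category attached to the model $H\otimes_R\mathbb F_2$. By Proposition 4.2, $\mathcal C_R$ is smooth and proper, and its Hochschild homology reduces to $\mathbb F_2^n$.

The group $K_0$ of a connective $R$-algebra does not change on reduction to $\mathbb F_2$. By Lemma 4.1, we can therefore choose $P_1,\dots,P_n\in\mathcal C_R$ whose classes form a basis of $\ker(K_0(\mathcal P_R)\to K_0(L_R))$. By Proposition 4.2, their Gram determinant is $d(E)/d(F)=\pm1$. By Theorem 5.2 it is $1$ modulo $4$. Hence $d(E)=d(F)$. ∎

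The hypothesis that the equivalence exists over $\mathbb Z_2$, and not merely over $\mathbb F_2$, is needed in Step 3.

## 7. Proof of Theorem C

The embedding for $m\le n$ is clear. Suppose $m>n$ and $L_2^{\otimes m}$ embeds in $W=L_2^{\otimes n}$, unitally or not. Then $W$ contains $m$ commuting algebraically independent elements, and so a unital polynomial subalgebra $P=k[x_1,\dots,x_m]$. Let $Q$ be its fraction field.

Localizing $P_A$ gives a projective bimodule resolution of $L_2$ of length one. So $W$ has one of length $n$. Apply the exact functor $Q\otimes_P-\otimes_PQ$. It takes $W\otimes_kW$ to a free $Q\otimes_kQ$-module. Thus $N=Q\otimes_PW\otimes_PQ$ has projective dimension at most $n$ over $Q\otimes_kQ$.

The kernel of $Q\otimes_kQ\to Q$ is generated by a regular sequence of length $m$. Hence $\operatorname{Ext}^i(Q,-)$ vanishes on projective modules for $i<m$. Dimension shifting gives $\operatorname{Hom}(Q,N)=0$. But the inclusion $P\subset W$ localizes to an inclusion $Q\subset N$, a contradiction. ∎
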